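\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\title{The positive mass theorem \\ for hyperbolic conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\RR}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calJ}{{\mathcal J}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\frakm}{{\mathfrak m}}

\begin{document}

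\maketitle

\begin{abstract}
Let $(M^4,g)$ be complete with scalar curvature $R \geq -12$, and suppose that one of its ends is asymptotically
locally hyperbolic, with an incompressible closed hyperbolic $3$-manifold as conformal infinity. We prove that the
mass of this end is at least that of the extremal Kottler metric, and that equality holds only for that metric.
The other ends are arbitrary and minimal boundary is allowed. The result follows from a sharp inequality of Willmore
type, which bounds an integral of the mean curvature of a boundary from below by its simplicial volume. A version of
this inequality holds in dimensions four to seven. In dimensions five to seven it reduces the positive mass
theorem to the mapping form of Schoen's volume conjecture.
\end{abstract}

\section{Introduction}
An asymptotically locally hyperbolic (ALH) end of a manifold $(M^{n+1},g)$ has a mass, and the basic question about it
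is how small it can be when $R_g \geq -n(n+1)$. The answer depends on whether the conformal infinity $N$ is
spherical, flat or hyperbolic. For the round sphere the mass is nonnegative \cite{Wa}, \cite{CH}, \cite{ACG}; see
\cite{HKLZ} for recent work in all dimensions, and \cite{OA} for the Penrose inequality when $n=2$. For an
incompressible flat torus it is again nonnegative \cite{CGNP}, \cite{GT}. Some topological condition is needed here,
because of the solitons of Horowitz and Myers \cite{HM}, whose minimizing property was proved by Brendle and Hung \cite{BH}.

This paper concerns the third case, where $(N^n,\gamma_0)$ is a closed, connected, oriented hyperbolic manifold. The models
are the Kottler metrics
\begin{equation}
\frac{d\rho^2}{\rho^2 - 1 - 2m\rho^{1-n}} + \rho^2\gamma_0 .
\label{eq:kottler}
\end{equation}
Set
\[
\rho_* = \Big(\frac{n-1}{n+1}\Big)^{1/2}, \qquad m_* = -\frac{\rho_*^{\,n-1}}{n+1}.
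\]
The metric (\ref{eq:kottler}) has a minimal boundary if $m > m_*$ and a naked singularity if $m<m_*$. If $m = m_*$ it is
complete on $\{\rho > \rho_*\}$, with one cylindrical end, and is called extremal. It has long been the
presumed ground state \cite{Bi}, \cite{EJM}. The bound $m \geq m_*$ is also implied by the Penrose inequality
conjectured in \cite{Gi}, \cite{CS} for $n = 2$ and in \cite{GWWX} for all $n$; the last of these papers treats graphs.
For $n=2$, Lee and Neves \cite{LN} proved the bound, with the supremum of the mass aspect in place of the mass, when the
horizon has the genus of $N$. They use inverse mean curvature flow and the Gauss--Bonnet theorem, and this has no
counterpart for $n \geq 3$. We know of no earlier proof of the sharp bound for general metrics in any such dimension.

We work with ends which have a smooth conformal compactification, as Mazzeo and Pacard \cite{MP} do in their
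construction of constant mean curvature (CMC) foliations. Thus an {\em ALH end with conformal infinity $(N,\gamma_0)$}
is an end $(0,x_0)\times N$ on which
\begin{equation}
g = \frac{dx^2 + \gamma(x)}{x^2}, \qquad \gamma(x) = \Big(1+\frac{x^2}{4}\Big)^2\gamma_0 + x^{n+1}\tau + \calO(x^{n+2}),
\label{eq:alh}
\end{equation}
with $\gamma(x)$ smooth up to $x=0$. Its mass, normalized so that (\ref{eq:kottler}) has mass $m$, is
\[
m = \frac{n+1}{2n\,\omega}\int_N \tr^{\gamma_0}\tau \, dV_{\gamma_0}, \qquad \omega = \Vol(N,\gamma_0).
\]
The end is {\em incompressible} if $\pi_1(N) \to \pi_1(M)$ is injective. Ambient manifolds are always connected and
oriented. The mean curvature $H$ is the divergence of the unit normal. A boundary is {\em mean convex} if $H \geq 0$
for the outward normal, so minimal and empty boundaries are included.

\begin{theorem}
Let $(M^4,g)$ be complete, with mean convex boundary and $R_g \geq -12$. Then every incompressible ALH end
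with hyperbolic conformal infinity $(N^3,\gamma_0)$ has mass
\[
m \geq -\frac18 .
\]
Equality holds only if $(M,g)$ is the extremal Kottler space
\[
\big(\RR\times N,\ ds^2 + (\tfrac12 + e^{2s})\,\gamma_0\big).
\]
\label{th:mass4}
\end{theorem}

Nothing beyond completeness and the curvature bound is assumed about the other ends. The theorem comes from an inequality
which involves no asymptotics. Let $\|S\|$ denote simplicial volume and $v_3$ the volume of the regular ideal
tetrahedron, so that $v_3\|S\|$ is the hyperbolic volume of $S$ when $S$ is a hyperbolic $3$-manifold.

\begin{theorem}
Let $(X^4,g)$ be complete, with mean convex boundary and $R_g \geq -12$. If $S$ is a compact component of $\del X$ and
$\pi_1(S)\to\pi_1(X)$ is injective, then
\[
\int_S (3-H)_+^{3/2} \ \geq\ \Big(\frac32\Big)^{3/2} v_3\,\|S\| .
\]
\label{th:will4}
\end{theorem}

Equality holds for every one of the domains $\{s \leq s_0\}$ in the extremal Kottler space.

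Both theorems are special cases of results in dimension $n+1 \leq 7$. The level set $\{\rho = \mbox{const.}\}$ of the
extremal metric has mean curvature $n\,a(\rho)$, where
\[
a(\rho) = \big(1 - \rho^{-2} - 2m_*\rho^{-n-1}\big)^{1/2}
\]
increases from $0$ to $1$ on $[\rho_*,\infty)$. Define $W$ on $[0,\infty)$ by
\[
W(n\,a(\rho)) = \rho^{-n}, \qquad W(\theta) = 0 \quad \mbox{for } \theta \geq n.
\]
When $n=3$ we have $a = 1 - \frac12\rho^{-2}$, so $W(\theta) = \big(\frac23(3-\theta)_+\big)^{3/2}$.

\begin{definition}
For a closed $n$-manifold $Y$, possibly disconnected or empty, set
\[
\calV(Y) = \inf\{\Vol(Y,\gamma) : R_\gamma \geq -n(n-1)\}.
\]
If $S$ is a compact boundary component of $X$, let $\calV(X,S)$ be the infimum of $\calV(Y)$ over all smooth closed
hypersurfaces $Y$ in the interior of $X$ such that $S \cup Y$ is the boundary of a compact domain.
\end{definition}

These numbers do not depend on a metric on $X$. For connected $Y$, the first is a rescaled power of the negative part
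of the Yamabe invariant.

\begin{theorem}
Let $(X^{n+1},g)$, $3 \leq n \leq 6$, be complete, with mean convex boundary and $R_g \geq -n(n+1)$. Then
every compact component $S$ of $\del X$ satisfies
\[
\int_S W(H) \ \geq\ \calV(X,S).
\]
\label{th:will}
\end{theorem}

The mapping form of Schoen's conjecture \cite{Sc} for the hyperbolic manifold $N$ states that
\begin{equation}
\calV(Y) \geq \omega \quad \mbox{whenever there is a map $Y \to N$ of nonzero degree.}
\tag{S}
\end{equation}
By Perelman's work, (S) holds for every $N$ when $n=3$; see \S 2. Theorem~\ref{th:mass4} is therefore contained in

\begin{theorem}
Let $(M^{n+1},g)$, $3 \leq n \leq 6$, be complete, with mean convex boundary and $R_g \geq -n(n+1)$. An incompressible
ALH end whose hyperbolic conformal infinity satisfies {\rm (S)} has mass $m \geq m_*$. Equality holds only if $(M,g)$ is
the extremal Kottler space over $(N,\gamma_0)$.
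\label{th:mass}
\end{theorem}

For $n = 4,5,6$, condition (S) is a hypothesis which we do not prove. Theorems~\ref{th:mass4}, \ref{th:will4} and
\ref{th:will} are unconditional.

Cai and Galloway \cite{CG} used the Yamabe invariant to bound the area of a stable minimal hypersurface. Applied to a stable CMC hypersurface
near infinity, their argument falls short of the area of the model leaf by the factor
$\rho_*^{\,n}$, whereas the mass is a correction of relative size $\rho^{1-n}$. The usual remedy is to prescribe
the mean curvature as a function of distance, as with Gromov's $\mu$-bubbles \cite{Gr2}. This fails here because the mean
curvature of the model leaves increases outward, which gives the gradient term the wrong sign.

Instead we assign to each point of a hypersurface the radius $\rho$ of the model leaf with the same mean curvature.
Then $\int W(H)$ is the volume of the conformally rescaled induced metric $\rho^{-2}g$. If this volume is less than $\calV(X,S)$,
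a certain Schr\"odinger operator has a negative eigenvalue, and its first eigenfunction moves the hypersurface inward
without increasing $\int W(H)$. On the other hand $W$ is convex, and this allows us to produce a
hypersurface which cannot be moved further inward. Compactness is restored by jumps, an idea taken from the minimizing hulls of
Huisken and Ilmanen \cite{HI}. Our jumps go inward and create only pieces on which $W$ vanishes. For surfaces, a related link
between the Willmore equation and the Hawking mass appears in \cite{LMS}.

The plan of the paper is as follows. In \S 2 we collect the properties of $W$ and $\calV$. The inward deformation
is constructed in \S 3, for hypersurfaces of the low regularity that we shall meet, and \S 4 contains the proof of
Theorem~\ref{th:will}. In \S 5 we apply it to the leaves of the Mazzeo--Pacard foliation and prove Theorem~\ref{th:mass}.
Throughout, $3 \leq n \leq 6$.

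\section{The model and the Yamabe volume}

\subsubsection*{The function $W$}
\begin{lemma}
The function $W$ is convex, nonincreasing and $\calC^1$ on $[0,\infty)$. There is a continuous function $q \geq 0$ on
$[0,n]$ such that $q(n) = 0$, $qW' = -W$, and
\begin{equation}
\frac{n+1}{2n}\,(n^2-\theta^2) - \theta\, q(\theta) = \frac{n(n-1)}{2}\, W(\theta)^{2/n}.
\label{eq:ode}
\end{equation}
\label{le:W}
\end{lemma}
\begin{proof}
Put $z = \rho^{-n}$, $z_* = \rho_*^{-n}$ and $G(z) = a^2 = 1 - z^{2/n} - 2m_*z^{1+1/n}$. Then $G(z_*) = G'(z_*) = 0$,
and $G'' > 0 > G'''$ for $z>0$, term by term. Hence $G$ decreases from $1$ to $0$ on $[0,z_*]$, and $W|_{[0,n]}$ is the
inverse of $n\sqrt{G}$. The function $2GG'' - (G')^2$ vanishes at $z_*$ and has derivative $2GG''' < 0$ on $(0,z_*)$, so it
is positive there. This says that $\sqrt G$ is convex, and the inverse of a decreasing convex function is convex. The
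derivative of $\sqrt G$ has a finite nonzero limit at $z_*$ and tends to $-\infty$ at $0$. Thus $W$ is $\calC^1$, with $W'(n) = 0$.

Finally, take $q = -nz(\sqrt G)'$. Then
\[
\theta q = -\tfrac12 n^2 zG' = nz^{2/n} + n(n+1)m_*z^{1+1/n},
\]
and subtracting this from $\frac12 n(n+1)(1-G)$ gives (\ref{eq:ode}).
\end{proof}

\subsubsection*{Schr\"odinger operators}
\begin{lemma}
Let $(Y^n,\gamma)$ be closed and $y \in L^\infty(Y)$. If $-\Delta + \frac12 R_\gamma + y \geq 0$ as a quadratic form, then
\[
\calV(Y) \leq \int_Y \Big(\frac{2\,y_+}{n(n-1)}\Big)^{n/2}.
\]
\label{le:yam}
\end{lemma}
\begin{proof}
Both sides are additive over components, so let $Y$ be connected. Since $\frac{4(n-1)}{n-2} \geq 2$, H\"older's inequality gives
\[
\int_Y \Big(\frac{4(n-1)}{n-2}|\nabla u|^2 + R_\gamma u^2\Big) \geq -2\,\|y_+\|_{L^{n/2}}\,\|u\|_{L^{2n/(n-2)}}^2 .
\]
So the Yamabe constant of $\gamma$ is at least $-2\|y_+\|_{L^{n/2}}$. If it is nonnegative, $Y$ has a metric with $R \geq 0$,
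and $\calV(Y) = 0$ by scaling. If it is negative, it equals $-n(n-1)\Vol(\hat\gamma)^{2/n}$, where $\hat\gamma$ is the conformal
metric with scalar curvature $-n(n-1)$.
\end{proof}

The lemma will be combined with the Gauss equation, in the form used by Schoen and Yau. For a smooth hypersurface $\Sigma$ with
unit normal $\nu$ and second fundamental form $A$, whose trace-free part is $A_0$, this reads
\begin{equation}
-|A|^2 - \Ric(\nu,\nu) = \frac12 R_\Sigma + \frac{n+1}{2n}(n^2-H^2) - e,
\label{eq:gauss}
\end{equation}
where $e = \frac12\big(R_g + n(n+1) + |A_0|^2\big) \geq 0$.

\subsubsection*{Incompressible boundaries}
We use one consequence of Ricci flow with surgery: for every closed oriented $3$-manifold $Y$,
\begin{equation}
\calV(Y) \geq v_3\|Y\|.
\label{eq:perelman}
\end{equation}
Indeed, a metric with $R \geq -6$ has volume at least the total volume of the hyperbolic pieces in the geometric decomposition
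of $Y$, see \cite[\S 8]{Pe}, \cite[\S 93]{KL} and \cite{AST}, and this total equals $v_3\|Y\|$ \cite{Gr1}, \cite{So}. A map
$Y \to N$ of nonzero degree forces $\|Y\| \geq \|N\|$, so (\ref{eq:perelman}) implies (S) when $n=3$.

Now let $X$ and $S$ be as in Theorem~\ref{th:will}, with $\pi_1(S) \to \pi_1(X)$ injective. Let $\tilde X$ be the cover
corresponding to this subgroup. It is complete with mean convex boundary, and $S$ lifts to a compact boundary component whose
inclusion is an isomorphism on $\pi_1$. Every $Y$ in the definition of $\calV(\tilde X,S)$ is homologous to $S$.

Suppose that $n=3$. By Gromov's mapping theorem \cite{Gr1}, a map which is an isomorphism on $\pi_1$ preserves the $\ell^1$-seminorm
on real homology. Hence $\|Y\| \geq \|S\|$, and $\calV(\tilde X,S) \geq v_3\|S\|$. So {\em Theorem~\ref{th:will4} follows from
Theorem~\ref{th:will}}, applied to $\tilde X$.

Suppose next that $S$ is diffeomorphic to a hyperbolic manifold $N$ satisfying (S). As $S$ is aspherical, $\tilde X$ retracts onto
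it, and some component of $Y$ maps to $S$ with nonzero degree. In this case Theorem~\ref{th:will} yields
\begin{equation}
\int_S W(H) \geq \omega .
\label{eq:willN}
\end{equation}

\section{Moving a hypersurface inward}
Fix $p > n$ and a smooth function $h>0$ on the ambient manifold. For a closed hypersurface $\Sigma$ of Sobolev class $W^{2,p}$, with unit
normal $\nu$, we write
\[
\theta = H - h, \qquad \mbox{and} \qquad \calW(\Sigma) = \int_\Sigma W(\theta) \quad \mbox{if } \theta \geq 0 \mbox{ a.e.}
\]
The role of $h$ is to deal with the other ends of $X$. It will be small near $S$.

In this section $\Sigma$ is embedded in the interior, is of class $W^{2,r}$ for all $r<\infty$, and has $0 \leq \theta \leq n$.
We regard it as a graph over a smooth hypersurface $Y$, in a smooth product neighbourhood of $Y$. This gives a parametrization
$F_0 : Y \to \Sigma$, and function spaces are those of $Y$. The operator
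\begin{equation}
\calL = -\Delta_\Sigma - |A|^2 - \Ric(\nu,\nu) - \del_\nu h - \theta\, q(\theta)
\label{eq:L}
\end{equation}
has H\"older continuous leading coefficients, and its potential lies in every $L^r$, $r<\infty$.

\begin{proposition}
Suppose that $\Sigma$ is connected and that the least eigenvalue $\lambda$ of $\calL$ is negative. Then a collar of $\Sigma$, on the
side to which $-\nu$ points, has a $\calC^1$ foliation by $W^{2,p}$ hypersurfaces $\Sigma_s$, $0 \leq s \leq s_0$, with
$\Sigma_0 = \Sigma$ and
\[
\theta_s \geq 0, \qquad \calW(\Sigma_s) \leq \calW(\Sigma).
\]
Their unit normals form a continuous $W^{1,p}$ vector field, whose divergence is the mean curvature of the leaves.
\label{pr:push}
\end{proposition}

Formally one moves $\Sigma$ along $-f_0\nu$, where $f_0$ is the first eigenfunction. Since $\nu$ has only one derivative, we
replace it by a smooth field. We then prescribe $\theta_s$ exactly, in order to control it pointwise.

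\begin{proof}
{\bf The linearization.} In coordinates, the mean curvature of an immersion $F$ is affine in $\del^2F$, with coefficients depending
smoothly on $(F,\del F)$. Since $W^{2,p} \subset \calC^1$, the map $F \mapsto H(F)$ is smooth from $W^{2,p}$ to $L^p$. Its derivative
at $F_0$, in the direction of a vector field $\xi$ along $F_0$, is
\begin{equation}
\begin{split}
\calJ\xi & = -\langle \Delta\xi,\nu\rangle - 2\langle\nabla\xi,\nabla\nu\rangle - \Ric(\xi,\nu) \\
& = -\dv_\Sigma\langle\nabla\xi,\nu\rangle - \langle\nabla\xi,\nabla\nu\rangle - \Ric(\xi,\nu).
\end{split}
\label{eq:J}
\end{equation}
Here $\nabla$ is the ambient connection along $\Sigma$. For smooth data this follows by differentiating
$H = -g^{ij}\langle\nabla_i\del_jF,\nu\rangle$, and in general it follows by density. Because $L^{p/2} \subset W^{-1,p}$, the second line extends
$\calJ$ to a bounded map $W^{1,p} \to W^{-1,p}$. For this extension,
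\[
\calJ(f\nu) = -\Delta_\Sigma f - (|A|^2 + \Ric(\nu,\nu))f .
\]

Mollify the components of $\nu$ on $Y$ and extend them to the product neighbourhood. This gives smooth ambient vector fields $Z$
whose restrictions to $\Sigma$ converge to $\nu$ in $W^{1,p}$, and in particular uniformly. Set
\[
\calL_Z f = \calJ(fZ) - (Zh)f - \theta q(\theta) f .
\]
Since $W^{1,p}$ is an algebra, $\calL_Z \to \calL$ in the norm of operators $W^{1,p} \to W^{-1,p}$.

Let $\Lambda = 1-\lambda$. Then $\calL + \Lambda : W^{1,p} \to W^{-1,p}$ is injective, and it is a compact perturbation of the
isomorphism $1-\Delta_\Sigma$. So it is invertible, and so is $\calL_Z + \Lambda$ when $Z$ is close to $\nu$. By the first line of
(\ref{eq:J}), $\calL_Z$ is the sum of $-\langle Z,\nu\rangle\Delta_\Sigma$ and lower order terms with coefficients in $L^p$. Hence
$\calL_Z + \Lambda : W^{2,p} \to L^p$ is Fredholm of index zero. Being injective, it too is invertible.

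The first eigenfunction $f_0$ of $\calL$ lies in $W^{2,p}$, and by the Harnack inequality we may take it strictly positive. Put
\[
f = (\calL_Z + \Lambda)^{-1}f_0, \qquad \phi = \Lambda f - f_0 .
\]
Since $(\calL+\Lambda)f_0 = f_0$, we have $f \to f_0$ and $\phi \to |\lambda| f_0$ in $W^{1,p}$, hence uniformly, as $Z \to \nu$. Also
$\dv_\Sigma(fZ) \to Hf_0$ in $L^p$. Therefore the number
\[
I(Z) = \int_\Sigma \Big( W'(\theta)\,\phi + W(\theta)\,\big(\theta f - \dv_\Sigma(fZ)\big)\Big)
\]
converges to $\int_\Sigma \big(|\lambda|\,W'(\theta) - h\,W(\theta)\big)f_0$. This limit is negative unless $\theta = n$ a.e. Fix $Z$ so close to $\nu$
that $f$, $\phi$ and $\langle Z,\nu\rangle$ are strictly positive, and that $I(Z)<0$ unless $\theta = n$ a.e.

\medskip
\noindent{\bf The deformation.} Let $\Psi_t$ be the flow of $Z$. For small $v \in W^{2,p}(Y)$, let $F_v(y) = \Psi_{v(y)}(F_0(y))$, and define
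\[
\calN(v) = \theta(F_v) - \theta - \theta q(\theta)\, v + \Lambda v \ \in L^p(Y).
\]
This map is smooth, $\calN(0) = 0$, and $D\calN(0) = \calL_Z + \Lambda$. The inverse function theorem gives a smooth curve
$v_s \in W^{2,p}$ with $\calN(v_s) = -sf_0$, and $v_s = -sf + \calO(s^2)$. Let $\Sigma_s$ be the image of $F_{v_s}$. The equation for $v_s$ says that
\begin{equation}
\theta_s = \theta\,\big(1 + q(\theta)v_s\big) + s\phi + \calO(s^2) \qquad \mbox{in } L^\infty(Y).
\label{eq:thetas}
\end{equation}
Since $q$ is bounded and $\min\phi>0$, it follows that $\theta_s \geq 0$ for small $s \geq 0$.

If $\theta = n$ a.e., then $q(\theta) = 0$ and $\theta_s \geq n$, so $\calW(\Sigma_s) = 0$. In the other case, the area element is multiplied
by $1 - s\,\dv_\Sigma(fZ) + \calO(s^2)$, uniformly on $Y$. Together with (\ref{eq:thetas}) and $qW' = -W$, this gives
\[
\calW(\Sigma_s) = \calW(\Sigma) + sI(Z) + o(s) \leq \calW(\Sigma).
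\]

Finally, $Z$ is transverse to $\Sigma$ and $\del_sv_s<0$, so $(y,s) \mapsto F_{v_s}(y)$ is a $\calC^1$ diffeomorphism onto a collar. The unit
normal depends smoothly on $s$ with values in $W^{1,p}(Y)$, so it is continuous and of class $W^{1,p}$ on this collar. It has unit length, and hence its
divergence equals its tangential divergence, which is the mean curvature.
\end{proof}

\section{The innermost hypersurface}
We now prove Theorem~\ref{th:will}. We may assume that $H>0$ on $S$. Indeed, take $\psi$ supported near $S$ with outward normal
derivative $1$ there. For a suitable constant $K$ and small $\e>0$, the metric $(1+K\e)e^{2\e\psi}g$ satisfies the hypotheses and has $H>0$ on $S$,
and we can let $\e \to 0$ at the end.

\subsubsection*{Reduction to a compact domain}
The following choice of $h$ is the shielding device of \cite{Gr2} and \cite{LUY}. Fix $0<\delta<\min_S H$. Choose a smooth proper function $d \geq 0$
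on $X$, vanishing on $S$, with $|\nabla d| \leq 1$. The solution of $\chi' = \delta + \frac12\chi^2$, $\chi(0) = \delta$, blows up
at a finite time $D$. Let $\Omega \subset X$ be a compact domain with smooth boundary which contains $\{d \leq D\}$, and write
$\del\Omega = S \sqcup S_-$. Orient $S_-$ by the normal pointing into $\Omega$, and let $B>\delta$ be strictly larger than its mean curvature.

Multiply the right side of the differential equation by a cutoff function of $\chi$, equal to $1$ for $\chi \leq B$ and to $0$ for
$\chi \geq B+1$. The new solution $\chi$ exists for all time and reaches $B$ before time $D$. Set $h = \chi(d)$. Where $d<D$, the hypersurface
$S_-$ lies in $\del X$ and so has $H \leq 0$. Elsewhere $h \geq B$. Thus
\begin{equation}
h>0, \qquad |\nabla h| \leq \delta + \tfrac12h^2, \qquad H > h = \delta \ \mbox{ on } S, \qquad H<h \ \mbox{ on } S_- .
\label{eq:h}
\end{equation}

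\subsubsection*{Hulls and jumps}
By a {\em region} we mean a set of finite perimeter in $\Omega$ which contains a neighbourhood of $S_-$ and misses a neighbourhood of $S$. Sets are
identified up to measure zero. The boundary $\del E$ and the perimeter $P(E)$ are taken in the interior of $\Omega$, and $\del E$ is oriented by the normal
pointing out of $E$. Put
\[
\calA(E) = P(E) - \int_E h .
\]

\begin{definition}
A region $E$ is a hull if $\calA(E) \leq \calA(F)$ for all regions $F \supset E$. It is tight if
\begin{equation}
\calA(E) \leq \calA(F) + n\Vol(E\setminus F) \qquad \mbox{for all regions } F.
\label{eq:tight}
\end{equation}
\end{definition}

Tight regions are hulls. Since $\calA(E\cap F) + \calA(E \cup F) \leq \calA(E) + \calA(F)$, every hull $E$ satisfies
\begin{equation}
\calA(E\cap F) \leq \calA(F) \qquad \mbox{for all regions } F.
\label{eq:hull}
\end{equation}

We record three consequences of the divergence theorem, applied to the unit normal field of a foliation.
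\begin{enumerate}
\item[(a)] Let $C$ be a collar of $S_-$ whose parallel hypersurfaces have $H<h$. Then
$\calA(F\cup C) - \calA(F) \leq \int_{C\setminus F}(H-h) \leq 0$ for all regions $F$. In particular every hull contains $C$.
\item[(b)] Let $E_0$ be the complement of a thin collar of $S$ whose parallel hypersurfaces have $H>h$. Then
$\calA(F) - \calA(E_0) \geq \int_{F\setminus E_0}(H-h) \geq 0$ for all regions $F \supset E_0$, so $E_0$ is a hull. Also $P(E_0) \leq |S|$, and
therefore every hull $E\subset E_0$ has $P(E) \leq |S|$.
\item[(c)] Let $E$ be a hull, and let $E_s \subset E$ be obtained by moving one component of $\del E$ as in Proposition~\ref{pr:push}. If $F \supset E_s$,
then $\calA(E\cap F) \geq \calA(E_s)$ as in (b), because $\theta \geq 0$ on the leaves. By (\ref{eq:hull}), $E_s$ is a hull.
\end{enumerate}

A tight region satisfies $P(E) \leq P(F) + (n+\max h)\Vol(E \triangle F)$, so it is an almost minimizer of perimeter. We use the standard
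theory of such sets \cite{Ta}, \cite[Part III]{Ma}. In ambient dimension at most seven, their boundaries are embedded $\calC^{1,\alpha}$ hypersurfaces. If a
sequence of them, with a common constant, converges in $L^1$, then the boundaries converge in $\calC^1$ as single graphs. Outward and inward variations
in (\ref{eq:tight}) show that the weak mean curvature satisfies
\[
0 \leq \theta \leq n .
\]
By elliptic regularity, $\del E$ is then of class $W^{2,r}$ for all $r<\infty$.

\begin{lemma}
Let $E$ be a hull with $W^{2,p}$ boundary. Then $E$ contains a tight region $E'$ with $\calW(\del E') \leq \calW(\del E)$.
\label{le:jump}
\end{lemma}
\begin{proof}
Let $E'$ minimize $\calA - n\Vol$ among sets $F$ with $C \subset F \subset E$. By (a), it also minimizes among all regions contained in $E$. If
$F \supset E'$ is a region, then (\ref{eq:hull}) and minimality give $\calA(F) \geq \calA(E \cap F) \geq \calA(E')$. So $E'$ is a hull. For an arbitrary region $F$ we then have
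\[
\calA(F) \geq \calA(E' \cap F) \geq \calA(E') - n\Vol(E'\setminus F),
\]
so $E'$ is tight.

On $\del E' \setminus \del E$ the constraint is inactive, so $\theta = n$ and $W(\theta) = 0$. Near a point of $\del E' \cap \del E$, the two
hypersurfaces are graphs of $W^{2,p}$ functions with the same orientation. Their first and second derivatives agree almost everywhere on the set where the
functions agree. Hence
$\calW(\del E') = \int_{\del E \cap \del E'} W(\theta_{\del E}) \leq \calW(\del E)$.
\end{proof}

\begin{proposition}
There is a tight region $E \subset E_0$ such that $\calW(\del E) \leq \calW(\del E_0)$ and $\calL \geq 0$ on $\del E$.
\label{pr:inner}
\end{proposition}
\begin{proof}
Consider the class of tight regions $E \subset E_0$ with $\calW(\del E) \leq \calW(\del E_0)$. It is nonempty by (b) and Lemma~\ref{le:jump}.
Take a sequence $E_j$ in this class whose volumes tend to the infimum. We have $C \subset E_j \subset E_0$ and $P(E_j) \leq |S|$, so a subsequence converges in
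$L^1$ to a region $E$. By lower semicontinuity of the perimeter, $E$ is tight.

The boundaries converge in $\calC^1$. When we write them as graphs over one smooth hypersurface, their area elements converge uniformly. The functions
$\theta_j$ take values in $[0,n]$, and the weak form of the mean curvature equation shows that they converge weakly to $\theta$. Since $W$ is convex,
\[
\calW(\del E) \leq \liminf \calW(\del E_j).
\]
So $E$ is a member of least volume of the class.

Suppose that $\calL$ has a negative eigenvalue on some component of $\del E$. Proposition~\ref{pr:push} and (c) give a hull $E_s \subset E$ of
strictly smaller volume, with $\calW(\del E_s) \leq \calW(\del E)$. By Lemma~\ref{le:jump}, $E_s$ contains a member of the class. This is a contradiction.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{th:will}}
Let $\Sigma = \del E$ be given by Proposition~\ref{pr:inner}. If $\Sigma$ is empty, then $\calV(X,S) = 0$. Otherwise write $\Sigma$ as a graph over a smooth
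hypersurface $Y$, and approximate it in $W^{2,p}$ by smooth graphs $Y_j$. Each $Y_j$ bounds a compact domain together with $S$, so $\calV(Y_j) \geq \calV(X,S)$.

Form the operator (\ref{eq:L}) on $Y_j$, keeping the last term $\theta q(\theta)$ fixed as a function on $Y$. The induced metrics converge uniformly, and the potentials
converge in $L^{p/2}$ with $p/2>n/2$. By the Sobolev inequality, these operators are bounded below by $-\e_j$, where $\e_j \to 0$. By (\ref{eq:gauss}),
\[
-\Delta_{Y_j} + \tfrac12R_{Y_j} + y_j \geq 0, \qquad y_j = \e_j + \frac{n+1}{2n}(n^2 - H_j^2) + |\nabla h| - \theta q(\theta).
\]
The $y_j$ converge in $L^{n/2}$ to the corresponding function $y$ on $\Sigma$. There $H^2 = (\theta+h)^2 \geq \theta^2+h^2$, so (\ref{eq:h}) and (\ref{eq:ode}) give
\[
y \leq \frac{n+1}{2n}(n^2-\theta^2) - \theta q(\theta) + \delta = \frac{n(n-1)}{2}\,W(\theta)^{2/n} + \delta .
\]
Apply Lemma~\ref{le:yam} to $Y_j$, let $j \to \infty$ and use Minkowski's inequality. We obtain
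\[
\calV(X,S)^{2/n} \leq \calW(\Sigma)^{2/n} + \delta\,|\Sigma|^{2/n} \leq \calW(\del E_0)^{2/n} + \delta\,|S|^{2/n}.
\]
As the collar in (b) shrinks, $\calW(\del E_0)$ tends to $\int_S W(H-\delta)$. Letting $\delta \to 0$ completes the proof. \hfill $\Box$

\section{CMC foliations and the mass}
Let $M$ be as in Theorem~\ref{th:mass}. In this section a {\em leaf} is a smooth CMC hypersurface $\Sigma \cong N$ in the interior of $M$ which cuts off a product
neighbourhood of the given end, and has $0<H<n$ for the normal pointing towards that end. Its radius $r$ and Hawking mass $\frakm$ are defined by
\[
|\Sigma| = \omega\, r^n, \qquad 2\,\frakm(\Sigma) = r^{n+1}\Big(1-\frac{H^2}{n^2}\Big) - r^{n-1}.
\]

\begin{lemma}
Every leaf has $r>\rho_*$ and $\frakm \geq m_*$.
\label{le:lower}
\end{lemma}
\begin{proof}
Write $H = na(\rho)$ with $\rho>\rho_*$, and apply (\ref{eq:willN}) to the complement of the product neighbourhood. This gives $r \geq \rho$. Hence
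$H \leq na(r)$, which is the inequality $\frakm \geq m_*$.
\end{proof}

\subsubsection*{The foliation near infinity}
Since $\gamma_0$ has negative Yamabe constant, the end carries the CMC foliation of \cite{MP}. We need the expansion of its leaves, so we
repeat the implicit function argument in graph form.

Let $H(\e,u)$ be the mean curvature of $\{x = \e e^{-u}\}$, where $u \in \calC^{2,\alpha}(N)$. In terms of the mean curvature and normal for $\bar g = x^2g$,
it equals $x\bar H - n\,dx(\bar\nu)$. It follows that $\e^{-2}(H(\e,u) - n)$ extends smoothly to $\e=0$, as a map into $\calC^{0,\alpha}(N)$, with value
\[
-e^{-2u}\Big(\Delta_{\gamma_0}u + \frac{n-2}{2}|\nabla u|^2_{\gamma_0} + \frac n2\Big).
\]
The linearization at $u = 0$ is the invertible operator $n - \Delta_{\gamma_0}$. By (\ref{eq:alh}),
\[
H(\e,0) = H_\e - \frac{n+1}{2}\,\e^{n+1}\,\tr^{\gamma_0}\tau + \calO(\e^{n+2}), \qquad H_\e := n\,\frac{4-\e^2}{4+\e^2}.
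\]
So the equation $H(\e,u) = H_\e$ has a solution $u_\e$, depending smoothly on $\e \geq 0$, with
\[
u_\e = \e^{n-1}w + \calO(\e^n), \qquad (n-\Delta_{\gamma_0})w = \frac{n+1}{2}\,\tr^{\gamma_0}\tau .
\]
The average of $w$ is $m$. In the parameter $t = -\log\e$, the normal speed of the resulting leaves $\Sigma_t$ tends uniformly to $1$, so they foliate a
neighbourhood of infinity. Put $r_\e = \e^{-1}+\e/4$. Then
\[
1-\frac{H_\e^2}{n^2} = r_\e^{-2}, \qquad r(\Sigma_t) = r_\e\,\big(1 + m\e^{n-1} + \calO(\e^n)\big),
\]
and hence
\begin{equation}
\lim_{t\to\infty}\frakm(\Sigma_t) = m .
\label{eq:limit}
\end{equation}
With Lemma~\ref{le:lower}, this proves that $m \geq m_*$.

\subsubsection*{Monotonicity}
For $n=2$, monotonicity of the Hawking mass along CMC surfaces goes back to Bray \cite{Br}. In higher dimensions the following local version will suffice.

\begin{lemma}
Let $\Sigma_t$ be a smooth family of leaves with normal speed $f>0$, and set $c = \frac{n+1}{2n}(n^2-H^2)$. Suppose that, at every point,
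\begin{equation}
0 < \frac{\dot H}{f} < \frac{4c}{n+2}.
\label{eq:pinch}
\end{equation}
Then $\dot\frakm \geq 0$. If $\dot\frakm = 0$, then $\Sigma_t$ is umbilic and $f$ is constant on it.
\label{le:mono}
\end{lemma}
\begin{proof}
Put $y = c - \dot H/f$ and $y_0 = \frac12 n(n-1)r^{-2}$. By (\ref{eq:pinch}), $\frac{n-2}{n+2}c<y<c$. The variation formula for $H$ and (\ref{eq:gauss}) give
\[
\big(-\Delta + \tfrac12R_\Sigma + y - e\big)f = 0 .
\]
As $f>0$, this operator is nonnegative. Denote averages over $\Sigma_t$ by $\langle\cdot\rangle$. By Lemma~\ref{le:yam} and (S),
\[
y_0^{n/2} \leq \big\langle (y-e)_+^{n/2}\big\rangle \leq \big\langle y^{n/2}\big\rangle .
\]
The function $\Phi(z) = (c - z^{2/n})^{-1}$ is increasing, and $\Phi''$ has the sign of $(n+2)z^{2/n} - (n-2)c$. So it is strictly convex on an interval containing the values of
$y^{n/2}$. Jensen's inequality gives
\[
\frac{\langle f\rangle}{\dot H} = \big\langle\Phi(y^{n/2})\big\rangle \geq \Phi\big(\langle y^{n/2}\rangle\big) \geq \frac{1}{c-y_0}.
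\]
Since $\dot r = rH\langle f\rangle/n$, we conclude that
\[
\dot\frakm = \frac{H r^{n+1}}{n^2}\,\big((c-y_0)\langle f\rangle - \dot H\big) \geq 0 .
\]
In the case of equality, $y$ is constant and $e = 0$.
\end{proof}

On the foliation near infinity, $c \sim \frac12n(n+1)\e^2$ and $\dot H/f \sim n\e^2$. Since $\frac{2}{n+1}<\frac{4}{n+2}$, condition (\ref{eq:pinch}) holds for
large $t$. It also holds on every level set of the extremal metric. There $c < \frac12n(n+1)\rho^{-2}$ because $m_*<0$, and so
\begin{equation}
0 < \frac{\dot H}{f} = c - \frac{n(n-1)}{2\rho^2} < \frac{2c}{n+1}.
\label{eq:model}
\end{equation}

\subsubsection*{The case of equality}
Suppose that $m = m_*$. By (\ref{eq:limit}) and Lemmas~\ref{le:lower} and \ref{le:mono}, $\frakm(\Sigma_t) = m_*$ for all large $t$. These leaves are therefore umbilic and
equidistant. Thus $g = ds^2 + r(s)^2\gamma_1$ near infinity for a fixed metric $\gamma_1$, and $r'/r = H/n = a(r)$. The rescaled leaves converge to $(N,\gamma_0)$, so
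$\gamma_1$ is isometric to $\gamma_0$. Hence a neighbourhood of infinity in the extremal Kottler space embeds isometrically onto a neighbourhood of the end.

Let $\{\rho>\rho_1\}$, with $\rho_1 \geq \rho_*$, be the largest such set to which this map extends as an isometric embedding into the interior of $M$. Suppose that
$\rho_1>\rho_*$. By completeness, the map extends along normal geodesics to an isometric immersion of $\{\rho \geq \rho_1\}$. The boundary of this domain has strictly
negative mean curvature for its outward normal. So its image cannot touch the mean convex hypersurface $\del M$. Nor can it touch itself, because when two domains with
disjoint interiors touch, the sum of their outward mean curvatures at the contact point is nonnegative. The image of $\{\rho = \rho_1\}$ is thus an embedded leaf.

By (\ref{eq:model}), the Jacobi operator of this leaf is $-\Delta$ plus a positive constant. The implicit function theorem continues the CMC foliation across it, and
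(\ref{eq:pinch}) persists by continuity. The new leaves have $\frakm \leq m_*$ by Lemma~\ref{le:mono}, and $\frakm \geq m_*$ by Lemma~\ref{le:lower}. So they too are umbilic and
equidistant, with $r'/r = a(r)$, and the embedding extends beyond $\rho_1$. This contradiction shows that $\rho_1 = \rho_*$.

The extremal Kottler space is complete, so its image in $M$ is closed as well as open. It is therefore all of $M$. This proves Theorem~\ref{th:mass}, and with it
Theorem~\ref{th:mass4}. \hfill $\Box$

\medskip

The method does not give the Penrose inequality for these ends. If $m_*$ is replaced by a larger mass, the identity (\ref{eq:ode}) still holds. However, $G$ then has a
simple zero at the horizon, so $W$ is concave near $0$, and the semicontinuity used in Proposition~\ref{pr:inner} is lost.

\end{document}
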